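\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Symplectic Flexibility for Spheres, Tori and Generic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A Riemannian metric $g$ on a closed surface $M$ determines a unit disk bundle $D_g\subset T^*M$. The Liouville form $\theta$ restricts to a contact form on its boundary $S_g$, whose Reeb flow is the geodesic flow. In negative curvature, D. Burns and R. Hind \cite{bh} found two kinds of rigidity in this situation. The exact symplectic manifold $D_g$ determines $g$, by the theorem of J.-P. Otal \cite{otal} and C. Croke \cite{croke}. Also, within an open class of domains with Anosov boundary, the interior of a domain determines its closure. They asked what remains of this in genus $0$.

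Our main result settles the first kind of rigidity for every metric in genus $0$ and $1$.

\begin{theorem}\label{main}
Let $g$ be any smooth Riemannian metric on $S^2$, or any smooth non-flat Riemannian metric on $T^2$. For every $d$ there is a smooth family of pairwise non-isometric metrics $g_s$, with $s$ in a ball about $0\in\R^d$ and $g_0=g$, and a smooth family of compactly supported Hamiltonian diffeomorphisms $\Phi_s$ of $T^*M$, such that
\[
\Phi_s(D_g)=D_{g_s}\qquad\text{and}\qquad \Phi_s^*\theta=\theta\ \text{ near } S_g .
\]
In particular the geodesic flows of the $g_s$ are all smoothly conjugate, with time preserved. The $g_s$ are conformal to $g$.
\end{theorem}

Analyticity does not restore rigidity.

\medskip\noindent
{\bf Theorem 1$'$.} {\it If $g$ is real-analytic, the metrics $g_s$ can be taken real-analytic.}
\medskip

\begin{corollary}\label{class}
A closed orientable Riemannian surface of genus at most one is determined up to isometry by the smooth conjugacy class of its geodesic flow if and only if it is a flat torus. Every non-flat torus has deformations, with arbitrarily many parameters, through pairwise non-isometric metrics with the same marked length spectrum and area.
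\end{corollary}

The earlier examples known to us come from very special flows. The Zoll metrics on $S^2$, constructed in abundance by V. Guillemin \cite{guillemin}, have conjugate geodesic flows, as A. Weinstein observed; see \cite{abhs}. This already shows that the round sphere is not rigid. Croke and B. Kleiner \cite{ck} used Zoll metrics of revolution to produce examples on every closed manifold. Spheres of revolution were treated by A. Abbondandolo and M. Mazzucchelli \cite{am}, and Liouville tori by Y. Li \cite{li}. Theorem \ref{main} assumes nothing about symmetry, curvature or dynamics. It applies to generic metrics, to all non-flat perturbations of a flat torus, and to the analytic spheres with Bernoulli geodesic flow of \cite{bg}.

We turn to the second kind of rigidity. Y. Eliashberg and H. Hofer \cite{eh} constructed domains whose interiors are symplectomorphic although their closures are not. On the other hand the interior does determine the action spectrum of a nondegenerate boundary \cite{cfhw}, so one could hope that it determines a generic boundary altogether. We show that one elliptic orbit is enough to prevent this, in any dimension.

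Fix a Liouville domain of dimension $2n\ge4$ with cooriented contact boundary $(Y,\xi)$. Each contact form $\alpha$ for $\xi$ is induced on the boundary of a domain $W_\alpha$ in the completion. Let $\mathcal E$ be the set of $\alpha$ having a closed Reeb orbit whose linearized return map has $2n-2$ distinct eigenvalues on the unit circle. This set is open in the $C^\infty$ topology.

\begin{theorem}\label{unseen}
For $\alpha$ in a residual subset of $\mathcal E$, every $C^\infty$ neighbourhood of $\alpha$ contains a continuum of contact forms $\alpha'$ such that the interiors of the $W_{\alpha'}$ are all exact symplectomorphic to the interior of $W_\alpha$, while no two of the closed domains $W_{\alpha'}$ are exact symplectomorphic.
\end{theorem}

For instance, the theorem applies to a generic smooth convex domain in $\R^{2n}$ near an irrational ellipsoid. Its proof is in Section \ref{sec:unseen} and is independent of the proof of Theorem \ref{main}.

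\medskip\noindent
{\bf Proof of Corollary \ref{class}.}
By \cite{ck}, a closed Riemannian manifold with a nonzero parallel vector field is isometric to any manifold whose geodesic flow is $C^1$ conjugate to its own. This covers flat tori, and Theorem \ref{main} covers all other metrics. The maps $\Phi_s$ are isotopic to the identity, so they carry closed geodesics to closed geodesics of the same length and free homotopy class. They preserve volume, and the volume of $D_g$ is a fixed multiple of the area of $g$. \qed

\subsection{Relations with integrable systems}

Write $g=\lambda\hat g$ with $\hat g$ of constant curvature, so that $S_g=\{|p|^2=\lambda\}$. We look for Hamiltonians, polynomial in $p$, which move this hypersurface through hypersurfaces of the same form. This leads to a sequence of nonlocal evolution equations for $\lambda$.

When $\hat g$ is flat these equations are not new. They form the dispersionless limit of the Novikov--Veselov hierarchy \cite{vn}. This limit goes back to I. Krichever \cite{krichever}, and B. Konopelchenko and A. Moro \cite{km} studied it as a hierarchy of deformations of the plane eikonal equation. Three further things are needed for Theorem \ref{main}. We define the equations globally on the sphere, using the operators of Guillemin and Kazhdan \cite{gk}. We solve them for arbitrary smooth initial data. Finally we show that they move every metric other than a flat one in infinitely many independent directions.

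\subsection{The case of higher genus}

Each equation starts from a holomorphic section of a positive power of the tangent bundle. There are none in genus at least two, and there Anosov metrics are determined by their marked length spectrum \cite{glp}. We do not know whether a generic metric of higher genus is determined by its geodesic flow. We prove nothing about the rigidity of negatively curved metrics in higher dimensions. Also, the domains produced by Theorem \ref{unseen} in a cotangent bundle need not be Riemannian.

\section{A technical lemma}

In this section we write down the evolution equations and solve them. Let $(M,\hat g)$ be the unit sphere or a flat torus, and let $X$ be the geodesic vector field on $S_{\hat g}$. Let $\Omega_k$ be the space of smooth complex functions on $S_{\hat g}$ with $a(e^{i\vartheta}p)=e^{ik\vartheta}a(p)$. These are the sections of a line bundle over $M$, and $\Omega_0=C^\infty(M,\C)$.

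We recall from \cite{gk} that $X=\eta_++\eta_-$, where $\eta_\pm$ are complex conjugate vector fields. The maps $\eta_\pm:\Omega_k\to\Omega_{k\pm1}$ are elliptic operators of order one on $M$, and $\eta_+^*=-\eta_-$. On the torus, $\eta_+=e^{i\vartheta}\p_z$ and $\eta_-=e^{-i\vartheta}\p_{\bar z}$. On the sphere, $\|\eta_-a\|^2=\|\eta_+a\|^2+\frac k2\|a\|^2$ for $a\in\Omega_k$. Hence on the sphere, for $k\ge1$,
\begin{equation}\label{sphere}
\eta_-\text{ is injective on }\Omega_k,\qquad \eta_+:\Omega_{k-1}\to\Omega_k\text{ is onto.}
\end{equation}
On both surfaces $\eta_+$ has a nonzero kernel in $\Omega_m$ for each $m\ge1$. Indeed, if $Z\neq0$ is a Killing field then $p(Z)$ is a first integral, so its $\Omega_1$ component and all powers of that component are killed by $\eta_+$.

Let $E:\Omega_{k+1}\to\Omega_k$ be the partial inverse of $\eta_+$ which vanishes on $(\operatorname{im}\eta_+)^\perp$ and takes values in $(\ker\eta_+)^\perp$. It is a classical pseudodifferential operator of order $-1$. Both $E$ and $\eta_\pm$ commute with the lifts of Killing fields.

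Fix an odd $m\geq1$ and $h\in\Omega_m$ with $\eta_+h=0$. For a real function $\lambda$ on $M$ define $a_k\in\Omega_k$, for $k=m,m-2,\dots,1$, by
\begin{equation}\label{rec}
a_m=h,\qquad a_{k-2}=-E\big(\lambda\,\eta_-a_k+k\,a_k\,\eta_-\lambda\big),
\end{equation}
and set
\[
F_h(\lambda)=\eta_-(\lambda a_1)\in\Omega_0,\qquad N_h(\lambda)=\re F_h(\lambda).
\]

\begin{lemma}\label{tech}
Let $N_1,\dots,N_n$ be operators of the form $N_h$, possibly with different values of $m$, and let $\lambda_0$ be smooth and positive. For $\tau$ near $0\in\R^n$ the problem
\[
\p_t\lambda=\sum_i\tau_iN_i(\lambda),\qquad \lambda|_{t=0}=\lambda_0
\]
has a positive solution for $0\le t\le1$ which is smooth in $(x,t,\tau)$. If $\lambda_0$ is real-analytic, the solution is real-analytic in $x$.
\end{lemma}

\begin{proof}
Let $Z^I$ denote an ordered product of $|I|$ Killing fields taken from a fixed basis. We use the Sobolev inner products $(a,b)_s=\sum_{|I|\le s}(Z^Ia,Z^Ib)_{L^2}$. Recall that $H^2$ is an algebra and that $H^3\subset C^1$. We first prove two estimates for $N=N_h$. In Steps 1 and 2, constants may depend on an upper bound for $\|\lambda\|_4$.

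\medskip\noindent
{\it Step 1. For real $\psi$,}
\begin{equation}\label{skew}
|(DN(\lambda)\psi,\psi)_0|\le C\|\psi\|_0^2 .
\end{equation}
We use the commutator estimate of Calder\'on and Coifman--Meyer \cite{cm}: if $A$ is a classical operator of order one, then $\|[A,\phi]\|_{L^2\to L^2}\le C_A\|\phi\|_{C^1}$. For $B$ of order zero, the identity $Z[B,\phi]=[ZB,\phi]-(Z\phi)B$ then bounds $[B,\phi]:L^2\to H^1$ in the same way.

Call an operator from $\Omega_0$ to $\Omega_k$ {\it admissible} if it is a finite sum $\sum\phi_iP_i+S$ of the following kind. The $P_i$ are classical operators of order zero, independent of $\lambda$, whose principal symbols are even in the covector. The $\phi_i$ are scalar functions with $\|\phi_i\|_{C^1}\le C$, and $\|S\|_{L^2\to H^1}\le C$.

This class is preserved by left multiplication by sections bounded in $C^1$. It is also preserved by left composition with $B=E\eta_-$. This follows from the commutator estimate, because the principal symbol of $B$ is a quotient of two linear symbols and so is even.

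By (\ref{rec}) we have $\|a_k\|_3\le C$. Let $\dot a_k$ be the derivative of $a_k$ in the direction $\psi$. Then $\dot a_m=0$ and
\[
\dot a_{k-2}=-B(\lambda\dot a_k+k\,a_k\psi)-(k-1)E(\dot a_k\,\eta_-\lambda-\psi\,\eta_-a_k).
\]
By descending induction each map $\psi\mapsto\dot a_k$ is admissible, and therefore so is $\psi\mapsto a_1\psi+\lambda\dot a_1$. Thus, up to an operator bounded on $L^2$, $DF_h(\lambda)$ is a finite sum of terms $\phi A$, with $A$ a fixed scalar operator of order one whose principal symbol is odd.

The transpose of such an $A$ for the bilinear pairing $\int uv$ is $-A$ modulo order zero. Hence
\[
2\int\phi\psi\,A\psi=\int\psi\,\phi A\psi+\int\psi\,A^{t}(\phi\psi)=-\int\psi\,[A,\phi]\psi+O(\|\psi\|_0^2)=O(\|\psi\|_0^2).
\]
Taking real parts gives (\ref{skew}).

\medskip\noindent
{\it Step 2. For $s\ge6$,}
\begin{equation}\label{energy}
|(N(\lambda),\lambda)_s|\le C_s\|\lambda\|_s^2 .
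\end{equation}
The expression $F_h(\lambda)$ is linear in $h$ and in each of the $j=(m+1)/2$ copies of $\lambda$ used to build it. The bilinear map in (\ref{rec}) is bounded from $H^3\times H^3$ to $H^3$, and from $H^1\times H^3$ and $H^3\times H^1$ to $H^1$. So, for any choice of $i$,
\begin{equation}\label{multi}
\|F_h(\lambda_1,\dots,\lambda_j)\|_0\le C\|\lambda_i\|_1\prod_{i'\ne i}\|\lambda_{i'}\|_3 .
\end{equation}
This handles the term $I=\emptyset$ of (\ref{energy}).

For $1\le|I|\le s$, expand $Z^IN(\lambda)$ by the Leibniz rule. The terms in which all derivatives fall on a single copy of $\lambda$ add up to $DN(\lambda)Z^I\lambda$, and (\ref{skew}) applies to them. In any other term the copies of $\lambda$ receive $n_1\ge n_2\ge\cdots$ derivatives, where $n_1\le s-1$ and $\sum n_i\le s$. By (\ref{multi}) its $L^2$ norm is at most $C\|\lambda\|_{n_1+1}\prod_{i\ge2}\|\lambda\|_{n_i+3}$.

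The total excess of these Sobolev indices over $4$ is
\[
(n_1-3)_++\sum_{i\ge2}(n_i-1)_+\le s-4 .
\]
For $n_1\ge3$ this follows from the two constraints, and for $n_1\le2$ the left side is at most $s/2-1$. Interpolation between $H^4$ and $H^s$ now bounds the term by $C_s\|\lambda\|_s$, which proves (\ref{energy}).

\medskip\noindent
{\it Step 3. Smooth solutions.}
Write $N_\tau=\sum\tau_iN_i$. Let $\Pi_\nu$ be the projection onto the first $\nu$ eigenspaces of the Laplacian of $\hat g$. It commutes with Killing fields, so it is orthogonal for each of our inner products. Solve the ordinary differential equation $\p_t\lambda^\nu=\Pi_\nu N_\tau(\lambda^\nu)$ with initial value $\Pi_\nu\lambda_0$.

By (\ref{energy}) with $s=6$ there is an $\epsilon>0$ such that, for $|\tau|\le\epsilon$, the solutions exist on $[0,1]$ and are bounded in $H^6$ independently of $\nu$. Since $C_s$ depends only on the $H^4$ bound, they are then bounded in every $H^s$.

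A derivative $\psi=\p_\tau^\beta\lambda^\nu$ satisfies $\p_t\psi=\Pi_\nu(DN_\tau(\lambda^\nu)\psi+R)$, where $R$ involves only lower $\tau$-derivatives. For $|I|\le s$ the commutator $[Z^I,DN_\tau(\lambda^\nu)]$ is bounded from $H^s$ to $L^2$, by the Leibniz rule and (\ref{multi}). So (\ref{skew}), Gronwall's inequality and induction on $|\beta|$ bound $\psi$ in every $H^s$. The equation then bounds the $t$-derivatives.

A subsequence of the $\lambda^\nu$ therefore converges smoothly in $(x,t,\tau)$ to a solution. This solution equals $\lambda_0$ when $\tau=0$, so it is positive for small $\tau$. Applying (\ref{skew}) along the segment between two smooth solutions shows that it is unique.

\medskip\noindent
{\it Step 4. Analytic solutions.}
Put $|a|_\rho=\sum_l\frac{\rho^l}{l!}\max_{|I|=l}\|Z^Ia\|_3$. A section is real-analytic exactly when this is finite for some $\rho>0$. In particular this holds for $h$. The Leibniz rule shows that products and the bilinear map in (\ref{rec}) are bounded for $|\cdot|_\rho$, uniformly in $\rho$. Also $|\eta_-a|_{\rho'}\le C|a|_\rho/(\rho-\rho')$ for $\rho'<\rho\le1$. So, for small $\rho$ and on bounded sets,
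\[
|N_\tau(\lambda)-N_\tau(\lambda')|_{\rho'}\le \frac{C|\tau|}{\rho-\rho'}\,|\lambda-\lambda'|_\rho .
\]
Together with $N_\tau(0)=0$, this is the hypothesis of the abstract Cauchy--Kowalevski theorem \cite{nishida}. That theorem gives a solution with a finite norm $|\cdot|_{\rho'}$ for a time proportional to $1/|\tau|$. By uniqueness it is the solution of Step 3.
\end{proof}

\section{Proof of the main theorem}

\subsection{Construction of a Hamiltonian isotopy}

Let $\lambda>0$ and $H=\frac12(|p|^2-\lambda)$, where $|p|$ is the norm for $\hat g$. Then $S_{\lambda\hat g}=\{H=0\}$. We write $X_H$ for the Hamiltonian vector field $\dot x=\p_pH$, $\dot p=-\p_xH$. With the $a_k$ of (\ref{rec}), define a complex polynomial on $T^*M$ by
\[
U_h=\sum_k|p|^ka_k(p/|p|).
\]

\begin{lemma}\label{lax}
We have $X_HU_h=F_h(\lambda)$ on $\{H=0\}$.
\end{lemma}

\begin{proof}
The field $X_H$ is the sum of $|p|X$ and the vertical field $\frac12d\lambda$. In an orthonormal frame at a point, $|p|^ka_k$ is a multiple of $\zeta^k$, where $\zeta=p_1+ip_2$. It follows that on $\{H=0\}$
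\[
X_H(|p|^ka_k)=\lambda^{(k+1)/2}\,\eta_+a_k+\lambda^{(k-1)/2}\big(\lambda\,\eta_-a_k+k\,a_k\,\eta_-\lambda\big).
\]
The first term vanishes for $k=m$, and the second equals $F_h(\lambda)$ for $k=1$. So it suffices to prove that
\begin{equation}\label{exact}
\eta_+a_{k-2}+\lambda\,\eta_-a_k+k\,a_k\,\eta_-\lambda=0\qquad(k\ge3).
\end{equation}
On the sphere this follows from (\ref{sphere}) and (\ref{rec}).

On the torus $\eta_+$ has a cokernel, and we must show that it is never met. Substituting $\bar\zeta=\lambda/\zeta$, we see that on $\{H=0\}$ the field $X_H$ acts on Laurent polynomials in $\zeta$ as the derivation
\[
\mathcal D=\zeta\,\p_z+\lambda\zeta^{-1}\p_{\bar z}+\lambda_{\bar z}\,\p_\zeta .
\]
We let $\mathcal D$ act also on formal Laurent series in $\zeta^{-1}$ with coefficients in $C^\infty(M,\C)$.

There is a formal series $P=\mu+P_1\mu^{-1}+P_3\mu^{-3}+\cdots$ in a new variable $\mu$ such that
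\[
\p_zP=\p_{\bar z}(\lambda/P).
\]
Indeed, the coefficient of $\mu^{-j}$ on the right involves only the $P_i$ with $i<j$. It has mean zero, so it lies in the image of $\p_z$.

Invert the relation $\zeta=P$ to get a series $\mu=\zeta+c_1\zeta^{-1}+c_3\zeta^{-3}+\cdots$. Applying $\mathcal D$ to the same relation gives
\[
\lambda_{\bar z}=P\,\p_zP+\lambda P^{-1}\p_{\bar z}P+(\p_\mu P)\,\mathcal D\mu .
\]
By the equation for $P$, the first two terms on the right add up to $\lambda_{\bar z}$. Hence $\mathcal D\mu=0$.

Now $h=Ae^{im\vartheta}$ with $A$ constant. Choose constants $b_i$ successively so that in
\[
A\mu^m+b_{m-2}\mu^{m-2}+\dots+b_1\mu=\sum_{k\le m}A_k\zeta^k
\]
the functions $A_{m-2},\dots,A_1$ have mean zero. This series is killed by $\mathcal D$, so the sections $A_ke^{ik\vartheta}$ satisfy (\ref{exact}). Having mean zero, they also satisfy (\ref{rec}). They are therefore equal to the $a_k$.
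\end{proof}

Let $\lambda_t$ be a solution given by Lemma \ref{tech}, with $N_i=N_{h_i}$. Let $H_t$ and $U_t=\sum\tau_iU_{h_i}$ be built from $\lambda_t$. Let $K_t$ be the function on $T^*M\setminus M$ which is homogeneous of degree one and equals $-\frac12\re U_t$ on $\{H_t=0\}$. Since $X_{H_t}$ is tangent to this hypersurface, Lemma \ref{lax} gives, along it,
\[
\p_tH_t+X_{K_t}H_t=-\tfrac12\p_t\lambda_t-X_{H_t}K_t=-\tfrac12\p_t\lambda_t+\tfrac12\sum\tau_iN_i(\lambda_t)=0 .
\]
So the flow of $K_t$ carries $\{H_0=0\}$ to $\{H_t=0\}$. It preserves $\theta$ because $K_t$ is homogeneous.

Cut off $K_t$ near the zero section and near infinity, and take the time-one map. We obtain a compactly supported Hamiltonian diffeomorphism which takes $D_{\lambda_0\hat g}$ to $D_{\lambda_1\hat g}$, preserves $\theta$ near the boundary, and depends smoothly on $\tau$.

\subsection{Nontriviality of the deformation}

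For each odd $m$ fix a nonzero $h\in\Omega_m\cap\ker\eta_+$, and write $F_m$ and $U_m$ for the corresponding functions.

\begin{lemma}\label{indep}
Let $\lambda>0$. The functions $F_1(\lambda),F_3(\lambda),F_5(\lambda),\dots$ are linearly independent over $\C$, unless $M$ is the torus and $\lambda$ is constant.
\end{lemma}

\begin{proof}
Suppose there is a nontrivial linear relation among them, and let $m$ be the highest index in it. The same combination of the $U_i$ is a polynomial $w=\sum_{k=1}^m|p|^kb_k$ with $b_k\in\Omega_k$ and $b_m\ne0$. By Lemma \ref{lax}, $X_Hw=0$ on $\{H=0\}$.

On the sphere, let $b_k$ be the lowest nonzero coefficient. The $\Omega_{k-1}$ component of $X_Hw=0$ says that $\eta_-(\lambda^kb_k)=0$. This contradicts (\ref{sphere}).

On the torus, $w=A\zeta^m+\cdots$ is a polynomial in $\zeta$ with $A\ne0$ constant, and $\mathcal Dw=0$. On $\{H=0\}$ its complex conjugate equals a polynomial $w^*=\bar A\lambda^m\zeta^{-m}+\cdots$ in $\zeta^{-1}$. Since $X_H$ is real, $\mathcal Dw^*=0$ too.

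We count dimensions, in the manner of Burchnall and Chaundy \cite{bc}. The top coefficient of a Laurent polynomial in $\ker\mathcal D$ is killed by $\p_z$, so it is constant. Hence the elements of $\ker\mathcal D$ with exponents in $[-ml,ml]$ form a space of dimension at most $2ml+1$. This space contains the $(l+1)^2$ products $w^i(w^*)^j$ with $0\le i,j\le l$. Taking $l$ large, we find a nonzero polynomial $R$ with constant coefficients such that $R(w,w^*)=0$.

For each $x\in M$, the map $\zeta\mapsto(w,w^*)(x,\zeta)$ therefore parametrizes one of the finitely many irreducible components $C$ of $\{R=0\}$. We claim that $C$ determines $\lambda(x)$.

The map lifts to a surjection from $\C P^1$ onto the normalization $\tilde C$ of the projective closure of $C$, so $\tilde C\cong\C P^1$. The only pole of $w$ is at $\zeta=\infty$, and the only pole of $w^*$ is at $\zeta=0$. So each of the two coordinate functions has a single pole on $\tilde C$, and the preimages of these poles are $\{\infty\}$ and $\{0\}$ respectively.

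Choose a coordinate $u$ on $\tilde C$, depending only on $C$, which puts these poles at $\infty$ and $0$. The lift is then $u=c\zeta^\delta$ for some $c\ne0$ and $\delta\geq1$. The coordinate functions have leading polar terms $\beta u^e$ and $\beta'u^{-e}$, where $\delta e=m$ and $\beta,\beta'$ depend only on $C$. Thus $A=\beta c^e$ and $\bar A\lambda(x)^m=\beta'c^{-e}$, which gives
\[
|A|^2\lambda(x)^m=\beta\beta'.
\]
This proves the claim. So $\lambda$ takes finitely many values, and is constant.
\end{proof}

\noindent
{\bf Proof of Theorems \ref{main} and 1$'$.}
By uniformization $g=\lambda_0\hat g$, and $\lambda_0$ is analytic if $g$ is. By Lemma \ref{indep} the functions $N_h(\lambda_0)=\re F_h(\lambda_0)$ and $N_{ih}(\lambda_0)=-\operatorname{Im}F_h(\lambda_0)$ span an infinite-dimensional space. Fix $n>2d+6$ and choose $N_1,\dots,N_n$ such that the $N_i(\lambda_0)$ are linearly independent.

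Let $\lambda^\tau$ be the solution of Lemma \ref{tech} at time one, and put $g^\tau=\lambda^\tau\hat g$. The previous subsection provides the required Hamiltonian diffeomorphisms for this family. It remains to pass to a subfamily with no isometric pairs.

We have $\p_{\tau_i}\lambda^\tau|_{\tau=0}=N_i(\lambda_0)$. Hence there is a map $\ell$, given by evaluating functions at $n$ suitable points, such that $\tau\mapsto\ell(\lambda^\tau-\lambda_0)$ is a local diffeomorphism. After reparametrizing we may assume that it is the identity on a ball $V\subset\R^n$.

An isometry between two of the $g^\tau$ lies in the conformal group $G$ of $\hat g$, a Lie group of dimension at most $6$. Define a smooth map $\sigma:V\times G\to\R^n$ by
\[
\sigma(\tau,\gamma)=\ell(\gamma^*g^\tau/\hat g-\lambda_0).
\]
If $g^{\tau'}$ is isometric to $g^\tau$, then $\tau'=\sigma(\tau,\gamma)$ for some $\gamma\in G$.

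Let $\mathcal Q$ be the space of polynomial maps $q:\R^d\to\R^n$ of degree at most two with $q(0)=0$. If $s'\ne0$ and $s'\ne s$, we can vary $q(s')$ freely while keeping $q(s)$ fixed. So the quadruples $(q,s,s',\gamma)$ with
\[
s'\notin\{0,s\},\qquad q(s)\in V,\qquad q(s')=\sigma(q(s),\gamma)
\]
form a manifold of dimension at most $\dim\mathcal Q+2d+6-n<\dim\mathcal Q$. Choose $q$ outside its projection to $\mathcal Q$. For $s$ in a small ball, the metrics $g_s=g^{q(s)}$ are then pairwise non-isometric. \qed

\section{Proof of the theorem on boundaries}\label{sec:unseen}

We shall obtain the forms $\alpha'$ as limits of conjugates of $\alpha$. This follows the conjugation method of Anosov and Katok \cite{ak} and the twisting idea of \cite{eh}. The main point is that a generic $\alpha\in\mathcal E$ has approximate symmetries which are far from all true symmetries.

\subsection{Construction of a symplectomorphism of interiors}

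The following is a version of the exhaustion argument of D. McDuff \cite{mcduff}.

\begin{lemma}\label{limit}
Let $\phi_t$, $0\le t<\infty$, be a piecewise smooth contact isotopy such that $\phi_t^*\alpha$ converges uniformly to a contact form $\alpha'$. Then the interiors of $W_{\alpha'}$ and $W_\alpha$ are exact symplectomorphic.
\end{lemma}

\begin{proof}
Let $r$ and $r'$ be the radial functions on the completion with $W_\alpha=\{r\le1\}$ and $W_{\alpha'}=\{r'\le1\}$. Lift $\phi_t$ to a homogeneous Hamiltonian isotopy $\hat\phi_t$ of the symplectization. The ratio $(r\circ\hat\phi_t)/r'=\alpha'/\phi_t^*\alpha$ is bounded above and below, and tends uniformly to $1$. So we can cut off the Hamiltonian where $r$ is very small, and extend $\hat\phi_t$ to the completion, without changing it on $\{r'\ge\frac12\}$.

Let $\delta_l=10^{-l}$ and $K_l=\{r'\le e^{-\delta_l}\}$ for $l\ge1$. Choose $t_1<t_2<\cdots$ so that
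\[
\{r\le e^{-3\delta_l/2}\}\subset\hat\phi_t(K_l)\subset\{r\le e^{-\delta_l/2}\}\qquad\text{for }t\ge t_l .
\]
Cutting off the Hamiltonian once more, we get Hamiltonian diffeomorphisms $\psi_l$ supported in $\{r\le e^{-\delta_l/4}\}$ such that $\psi_l\hat\phi_{t_l}=\hat\phi_{t_{l+1}}$ on $K_l$.

The maps $\Psi_l=\psi_1^{-1}\cdots\psi_{l-1}^{-1}\hat\phi_{t_l}$ satisfy $\Psi_{l+1}=\Psi_l$ on $K_l$. The supports of $\psi_1,\dots,\psi_{l-1}$ lie in $\hat\phi_{t_l}(K_l)$, so $\Psi_l(K_l)=\hat\phi_{t_l}(K_l)$. These sets exhaust the interior of $W_\alpha$, so the $\Psi_l$ fit together to give the required map.
\end{proof}

\subsection{Approximate symmetries}

An {\it integrable piece} of $\alpha$ will mean an open set $T^n\times B\subset Y$ on which $\alpha=\sum I_i\,d\vartheta_i$. Here $T^n=\R^n/\Z^n$, and $B$ is a small disk in a hypersurface of $\R^n_I$ whose Gauss map embeds it in the sphere. On $T^n\times\{I\}$ the Reeb flow is linear, in the direction normal to $B$ at $I$.

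\begin{lemma}\label{piece}
Forms with an integrable piece are dense in $\mathcal E$.
\end{lemma}

\begin{proof}
After a small perturbation we may assume that the elliptic orbit is nonresonant. Regard $Y$ as a hypersurface in the symplectization. The Birkhoff normal form and Borel's lemma give symplectic coordinates $(z,\vartheta_n,I_n)\in\C^{n-1}\times T^*S^1$ near the orbit, in which
\[
Y=\{I_n=\mathcal H(I_1,\dots,I_{n-1})+\mathcal R(z,\vartheta_n)\},\qquad I_i=\pi|z_i|^2,
\]
and $\mathcal R$ vanishes to infinite order at $z=0$. Removing $\mathcal R$ on a small neighbourhood of $z=0$ is a $C^\infty$-small change. So is making the Hessian of $\mathcal H$ nondegenerate there.

The new hypersurface contains a set $T^n\times B$ with the required Gauss map. On it, after translating $I$ by a constant, the contact form is $\alpha=\sum I_i\,d\vartheta_i+df$. Averaging over each torus shows that $\sum I_i\,d\vartheta_i$ is positive on the Reeb field, so the forms $\alpha-t\,df$, $0\le t\le1$, are all contact. Moser's method along the Reeb direction, which preserves the tori, then removes $df$.
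\end{proof}

Let $\mathcal K_j$ be the $C^2$ closure of the set of smooth diffeomorphisms $c$ of $Y$ such that $c$ and $c^{-1}$ have $C^3$ norm at most $j$. This set is compact. Write $\beta\sim_j\alpha$ if $\beta=c^*\alpha$ for some $c\in\mathcal K_j$. This is a closed and symmetric relation.

Fix a complete metric defining the $C^\infty$ topology on the contact forms for $\xi$. Let $\mathcal O_j$ be the set of $\alpha$ for which there is a contact isotopy $h_t$, $0\le t\le1$, with
\[
\operatorname{dist}(h_t^*\alpha,\alpha)<1/j\ \text{ for all }t,\qquad h_1^*\alpha\not\sim_j\alpha .
\]
The set $\mathcal O_j$ is open.

\begin{lemma}\label{dense}
Every form with an integrable piece lies in the closure of $\mathcal O_j$.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ has an integrable piece and that a neighbourhood of $\alpha$ misses $\mathcal O_j$. Shrink $B$ so that the coordinates extend past its closure. For $k$ in the open cone $\Gamma\subset\R^n$ of Reeb directions, let $I(k)\in B$ be the point with normal $k$. For a map $w:B\to\R^n$ put
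\[
Q_w(k)=k_1w_2(I(k))-k_2w_1(I(k)).
\]
This function is homogeneous of degree one on $\Gamma$.

Let $\chi(I)$ be homogeneous of degree one, with compact support in $B$, and let $v=\nabla\chi$. The maps $h_t(\vartheta,I)=(\vartheta+tv(I),I)$, extended by the identity, preserve $\alpha$. We can prescribe $v$ at one point, so we can arrange that $Q_v\not\equiv0$. As $Q_v$ vanishes near $\p\Gamma$, it is not linear. Multiplying $\chi$ by a constant, we can make the Hessian of $Q_v$ at some fixed point as large as we please.

We claim that there is a $c\in\mathcal K_j$ such that $y=h_1c^{-1}$ preserves $\alpha$ and maps every closed orbit in $T^n\times B$ to itself. By compactness of $\mathcal K_j$, it is enough to prove this for finitely many given orbits.

Choose forms $\alpha_i\to\alpha$ which have closed orbits converging to the given ones, and for which distinct simple closed orbits have distinct periods. To do this, first make the given orbits nondegenerate, using a perturbation whose $1$-jet vanishes along them. Then make a much smaller generic perturbation.

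For large $i$ we have $\operatorname{dist}(h_t^*\alpha_i,\alpha_i)<1/j$ for all $t$. Since $\alpha_i\notin\mathcal O_j$, it follows that $h_1^*\alpha_i=c_i^*\alpha_i$ for some $c_i\in\mathcal K_j$. Then $h_1c_i^{-1}$ preserves $\alpha_i$. It therefore preserves periods, and so it preserves each closed orbit of $\alpha_i$. Passing to a convergent subsequence of the $c_i$ proves the claim.

The map $y$ preserves the tori with rational Reeb direction, hence by continuity all the tori. It commutes with the Reeb flow, so it is a translation on each torus where that flow is minimal, hence on every torus. Thus $y(\vartheta,I)=(\vartheta+w(I),I)$ with $w$ of class $C^2$.

For $k\in\Gamma\cap\Z^n$, the fact that $y$ preserves the closed orbits gives $w(I(k))\in\R k+\Z^n$. Therefore $Q_w(k)\in\Z$. By homogeneity,
\[
\p_iQ_w(k)=\lim_{l\to\infty}\big(Q_w(lk+e_i)-Q_w(lk)\big)\in\Z .
\]
The gradient of $Q_w$ is continuous and takes integer values on a dense set of rays, so it is constant.

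Consequently $Q_v$ and $Q_{v-w}$ have the same Hessian. But $c=y^{-1}h_1$ is the translation by $v-w$, and $c\in\mathcal K_j$. So this Hessian is bounded in terms of $j$ and the piece alone. This contradicts the choice of $\chi$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{unseen}.}
By Lemmas \ref{piece} and \ref{dense}, the set $\mathcal E\cap\bigcap_j\mathcal O_j$ is residual in $\mathcal E$. Each $\alpha$ in it has the following property.
\begin{itemize}
\item[$(*)$] For every $j$ and every neighbourhood $\mathcal N$ of $\alpha$, there is a contact isotopy with $h_t^*\alpha\in\mathcal N$ for all $t$ and $h_1^*\alpha\not\sim_j\alpha$.
\end{itemize}
Composition with a fixed smooth diffeomorphism takes $\mathcal K_j$ into some $\mathcal K_{j'}$. So $(*)$ also holds for every pull-back of $\alpha$ by a contactomorphism.

To each finite binary word $\omega$ we attach such a pull-back $\alpha_\omega$ and a closed ball $\mathcal B_\omega$ centred at it. For the empty word we take $\alpha$ and a ball inside the given neighbourhood.

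The words of length $l$ are treated one at a time. If $\omega'$ is the parent of $\omega$, we use $(*)$ to choose $\alpha_\omega=h_1^*\alpha_{\omega'}$, with the path $h_t^*\alpha_{\omega'}$ in the interior of $\mathcal B_{\omega'}$. The forms already chosen are finitely many smooth pull-backs of $\alpha_{\omega'}$. So, by taking $j$ large, we ensure that $\alpha_\omega$ is not related by $\sim_l$ to any of them. We then choose balls $\mathcal B_\omega\subset\mathcal B_{\omega'}$ of radius at most $2^{-l}$, so small that forms in different balls of level $l$ are never related by $\sim_l$.

Each infinite word determines a smooth limiting contact form $\alpha'$. Concatenating the isotopies along the word and applying Lemma \ref{limit}, we see that $W_{\alpha'}$ and $W_\alpha$ have exact symplectomorphic interiors. The limits $\alpha',\alpha''$ of two different words are not related by $\sim_l$ for any $l$, so no diffeomorphism pulls back one to the other.

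Finally, an exact symplectomorphism of the closed domains would give a diffeomorphism $c$ of $Y$ with $c^*\alpha''=\alpha'+df$. It preserves the boundary orientation, so the forms $\alpha'+t\,df$, $0\le t\le1$, are all contact. Moser's method along the Reeb direction would then produce a diffeomorphism pulling back $\alpha''$ to $\alpha'$, which is impossible. \qed

\end{document}
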